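# Constancy of the volume density along geodesics under lower Ricci curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the volume density of an RCD$(K,N)$ space is constant along the interior of every geodesic. This establishes Naber's constant density conjecture, and shows that the regular set of a noncollapsed space is convex. Naber also conjectured that volumes of small balls vary at a Lipschitz rate along geodesics. This is false: for noncollapsed Ricci limits, the optimal rate is Hölder with exponent $1/2$. We also construct a collapsed Ricci limit whose regular set is not convex.

The proof treats the geodesic as a central axis carrying heat kernels with prescribed vertices. Its new ingredient is a Bochner estimate which bounds the derivative of the entropy along the axis by the product of two nonnegative defects.

## 1. Introduction

### 1.1. Lower curvature bounds and the geometry along geodesics

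A *Ricci limit* is a pointed measured Gromov–Hausdorff limit $(X,d,m)$ of complete $n$-manifolds with $\mathrm{Ric}\ge -k$. It is *noncollapsed* if the unit balls at the base points have volume bounded below, in which case we take $m=\mathcal H^n$. Ricci limits are examples of RCD$(-k,n)$ spaces, and such a space is likewise called noncollapsed if $m=\mathcal H^n$.

A point is *regular* if all its tangent cones are the same Euclidean space. In this paper, geodesics are minimising and have unit speed. A set is *convex* if it contains every geodesic joining two of its points.

Under a lower bound on sectional curvature, the infinitesimal geometry does not change along a geodesic.

**Theorem 1.1** (Petrunin [Pe]). *In an Alexandrov space, the tangent cones at the interior points of a geodesic are isometric, and the regular set is convex.*

Under a lower bound on Ricci curvature, it can change, but only continuously.

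**Theorem 1.2** (Colding–Naber [CN], Deng [De], rough version). *Let $\gamma$ be a geodesic in an RCD$(-k,n)$ space. There is $\alpha(n)>0$ such that, away from the endpoints and for small $r$,*
$$d_{GH}\big(B_r(\gamma(s_1)),B_r(\gamma(s_2))\big)\le Cr|s_1-s_2|^{\alpha(n)}.$$

Colding and Naber gave noncollapsed examples in which the tangent cones do vary. Naber conjectured that volumes behave better.

**Conjecture** ([Na, Conjecture 3.3]). *Let $\gamma:(-2,2)\to X$ be a geodesic in a Ricci limit, let $s_1,s_2\in(-1,1)$, and set $q(r)=m(B_r(\gamma(s_1)))/m(B_r(\gamma(s_2)))$.*

1. *(Lipschitz rate) $|q(r)-1|\le C(n,k)|s_1-s_2|$.*
2. *(Constant density) If $X$ is noncollapsed, then $q(r)\to1$ as $r\to0$.*

(The "$-1$" in the first item is missing in [Na], an evident misprint.)

It is shown in [CN] that almost every pair of points is joined by a geodesic of regular points. Convexity of the regular set is obtained there for noncollapsed limits with *two-sided* Ricci bounds. This leaves a second problem.

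**Question.** *Is the regular set convex under a lower Ricci bound alone?*

We settle both problems.

**Theorem 1.3** (Main theorem, rough version). *The constant density conjecture is true, and the Lipschitz rate conjecture is false. The regular set is convex in noncollapsed spaces, but need not be convex in collapsed Ricci limits.*

### 1.2. Main theorem

The *volume density* of an RCD$(-k,N)$ space at $x$ is
$$\Theta(x):=\lim_{r\to0}\frac{m(B_r(x))}{\omega_Nr^N}\in(0,\infty],\qquad \omega_N:=\frac{\pi^{N/2}}{\Gamma(1+N/2)}.$$

**Theorem 1.4** (Main theorem, more precise version). *Let $\gamma:[0,L]\to X$ be a geodesic in an RCD$(-k,N)$ space, $1<N<\infty$.*

1. *The function $\Theta\circ\gamma$ is constant on $(0,L)$. Its value there is at least the density at either endpoint.*
2. *If $X$ is noncollapsed and one point of $\gamma$ is regular, then every interior point of $\gamma$ is regular.*
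3. *If $X$ is a noncollapsed Ricci limit, then $s\mapsto r^{-n}\mathcal H^n(B_r(\gamma(s)))$ is $1/2$-Hölder away from the endpoints, uniformly for small $r$. For $n\ge3$, no better modulus of continuity holds uniformly among such spaces.*

*Moreover, there is a collapsed Ricci limit with two regular points joined by a unique geodesic, all of whose interior points are singular.*

The quantitative statements are in Section 3.

**Remarks on Theorem 1.4**

**1.4a.** Items 1 and 2 do not require a smooth approximation, and $X$ may have boundary.

**1.4b.** For three-dimensional noncollapsed limits, item 1 gives the full analogue of Theorem 1.1. See Corollary 3.2.

**1.4c.** In collapsed spaces we obtain the exponent $1/2$ for the heat kernel entropy, a smoothed logarithm of the volume. We do not determine the best exponent for the volumes of balls in that case, beyond showing that it is at most $1/2$.

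### 1.3. Overview of the proof

Our scheme resembles that of Graf's proof of the stability of Minkowski space for spacelike-characteristic data [Gr]. There, the constructions are anchored to a geodesic, the *central axis*, by null cones with prescribed vertices. Limits at the vertices give initial data for transport equations, and derivatives along the axis are better behaved than the others. A *mean value argument* selects a tube around the axis on which a bulk estimate controls the flux. We use no theorem of [Gr], but each of these steps has a counterpart here.

**Cones with prescribed vertices.** The analogues of the null cones are the heat kernels issued from the points $\gamma(s)$. Let $\mathcal N(s,t)$ be their normalised entropy at time $t$. Its vertex limit, as $t\to0$, is $\log\Theta(\gamma(s))$.

**Two defects.** The *conical defect* $\mathfrak c\ge0$ is the source term in the transport equation for $\mathcal N$ in $t$. It is therefore integrable against $dt/t$. The *axial defect* $\mathfrak a\ge0$ measures the loss of slope along $\gamma$ of the distance to $\gamma(0)$ under the heat flow. Since $\gamma$ minimises, $\int\mathfrak a\,ds\lesssim t$.

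**The mixed Bochner estimate.** Scaling suggests only $|\partial_s\mathcal N|^2\lesssim 1/t$. We apply an integrated Bochner inequality to all linear combinations of the distance function and the logarithm of the heat kernel. This yields
$$|\partial_s\mathcal N|^2\le\frac N{2t}\,\mathfrak a\,\mathfrak c. \tag{1.1}$$

**The mean value argument.** The axial defect cancels the factor $1/t$. We then select scales $t_i\to0$ at which $\int\mathfrak c\,ds\to0$. At these scales the oscillation of $\mathcal N$ along the axis tends to zero, so the vertex limits coincide.

### 1.4. Comparison to previous works

1. To our knowledge, [CN] and [De] are the closest results, and neither part of the Conjecture was previously decided. They compare balls by following a gradient flow. Our proof of constant density constructs no map between balls and does not use Theorem 1.2.
2. Smoothing the distance to the endpoints by the heat flow is an idea of [CN]. Proposition 5.1 and Lemma 6.1 are variants of their estimates. Our examples borrow their device of deforming a cross-section while fixing its volume form.
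3. The monotonicity of the entropy and its relation to volume ratios go back to Ni [Ni]. A related entropy is central in [CJN]. For Ricci flows, Bamler [Ba] proved the bound $|\nabla\mathcal N|^2\le n/2t$. The gain in (1.1) consists of the two defects.
4. The Bochner inequality we use is due to Bakry–Ledoux [BL], and to Erbar–Kuwada–Sturm [EKS] for RCD spaces. The axial defect is related to the heat kernel deformation of the metric studied by Gigli–Mantegazza [GM].
5. Other problems from [Na] have been addressed recently, including the scalar curvature integral [Xu, Sc] and bi-Lipschitz charts at regular points [OA]. These results are not used here.

### 1.5. Organisation of the paper

- Section 2 fixes notation and recalls the results we cite.
- Section 3 states the exact theorems and deduces the main one from Propositions 4.1 and 5.1.
- Sections 4 and 5 prove these propositions, and Section 6 treats volumes of balls.
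- Appendix A computes the vertex limits. Appendices B and C contain the examples.

## 2. Definitions & formulas

### 2.1. Spaces and densities

Let $(X,d,m)$ be an RCD$(-k,N)$ space with $k\ge0$, $1<N<\infty$ and $\operatorname{supp}m=X$. Let $v_{k,N}(r)\sim\omega_Nr^N$ be the model volume function. By the Bishop–Gromov inequality,
$$\vartheta(x,r):=m(B_r(x))/v_{k,N}(r)$$
is nonincreasing in $r$. Hence $\Theta=\sup_r\vartheta(\cdot,r)$ is lower semicontinuous.

If $X$ is noncollapsed, then $\Theta\le1$, with equality exactly at regular points. Volumes of balls are continuous under noncollapsed convergence. See [CC, DG].

### 2.2. The heat flow

Let $P_t=e^{t\Delta}$, let $p_{x,t}$ be the heat kernel with vertex $x$, and let $\mu_{x,t}=p_{x,t}\,m$. This is a probability measure. We always take $0<t\le1$, and we use the following results.

**Gaussian bounds** [JLZ]. The kernel is continuous, and locally Lipschitz in space. For $0<\epsilon<1$ there is $C=C(k,N,\epsilon)$ such that, with $V=m(B_{\sqrt t}(x))$ and $d_x=d(x,\cdot)$,
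$$p_{x,t}\ge\frac1{CV}e^{-\frac{d_x^2}{(4-\epsilon)t}},\qquad p_{x,t}+\sqrt t\,|\nabla p_{x,t}|\le\frac CVe^{-\frac{d_x^2}{(4+\epsilon)t}}. \tag{2.1}$$

**Second moments** [EKS, Theorem 3, with one of the two times equal to zero]. For $x,z\in X$,
$$\int d_z^2\,d\mu_{x,t}\le e^{kt}\big(d(x,z)^2+2Nt\big). \tag{2.2}$$

**The Bakry–Ledoux inequality** [EKS, Theorem 4]. For $f\in W^{1,2}$, almost everywhere,
$$|\nabla P_tf|^2+\frac{2t}N(\Delta P_tf)^2\le e^{2kt}P_t|\nabla f|^2. \tag{2.3}$$
The coefficient in [EKS] is $4kt^2/(N(1-e^{-2kt}))$, which is at least $2t/N$.

**The local Sobolev-to-Lipschitz property** (see [AGS]). Let $F$ be a continuous Sobolev function with $|\nabla F|\le G$ almost everywhere, where $G$ is continuous. Then the pointwise slope $\operatorname{lip}F$ is at most $G$ everywhere.

**Entropy dissipation** [AGS, AGMR]. Set
$$E(x,t):=\int\log p_{x,t}\,d\mu_{x,t},\qquad I(x,t):=\int|\nabla\log p_{x,t}|^2\,d\mu_{x,t}.$$
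The function $I$ is lower semicontinuous. For each $x$, the function $E(x,\cdot)$ is locally absolutely continuous, and $\partial_tE=-I$ almost everywhere.

### 2.3. The axis and the defects

Fix a geodesic $\gamma:[0,L]\to X$ and $0<\delta\le\min(1,L/4)$. Put
$$\Lambda:=[\delta,L-\delta],\qquad b:=d_{\gamma(0)},\qquad \bar b:=d_{\gamma(L)}.$$
In Sections 2–6, the constants in $\lesssim$ and $O(\cdot)$ depend only on $k,N,L,\delta$.

The *normalised entropy* and the *conical defect* are
$$\mathcal N(x,t):=-E(x,t)-\frac N2\log(4\pi et),\qquad \mathfrak c(x,t):=e^{2kt}-\frac{2t}NI(x,t).$$
We write $\mathcal N(s,t)$ and $\mathfrak c(s,t)$ when $x=\gamma(s)$. The *axial defect* is
$$\mathfrak a(s,t):=e^{2kt}-a(s,t)^2,\qquad a(s,t):=\partial_s\big[P_tb(\gamma(s))\big].$$

From (2.1) and (2.2) we have
$$\mathcal N(x,t)=\log\vartheta(x,\sqrt t)+O(1). \tag{2.4}$$
Entropy dissipation gives the transport equation
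$$t\,\partial_t\mathcal N=-\frac N2\,\mathfrak c+\frac N2(e^{2kt}-1). \tag{2.5}$$

## 3. Main results

### 3.1. Main theorem

**Theorem 3.1** (Main theorem, version 2). *For every $t\in(0,1]$, the function $\mathcal N(\cdot,t)$ is Lipschitz on $\Lambda$, and*
$$\int_\Lambda|\partial_s\mathcal N|^2ds\lesssim1,\qquad\Big(\int_\Lambda|\partial_s\mathcal N|\,ds\Big)^2\lesssim\int_\Lambda\mathfrak c\,ds. \tag{3.1}$$
*The function $\Theta\circ\gamma$ is constant on $(0,L)$, with value at least $\max\{\Theta(\gamma(0)),\Theta(\gamma(L))\}$.*

**Corollary 3.2.**

1. *The sets $\{\Theta\ge\theta\}$ and $\{\Theta>\theta\}$ are convex for every $\theta$. In a noncollapsed space, a geodesic which meets the regular set has its interior in the regular set.*
2. *In a three-dimensional noncollapsed Ricci limit, all tangent cones at all interior points of a geodesic are isometric.*
3. *Given $n,k,L,\delta$ and $\theta,\epsilon>0$, there is $r_0>0$ with the following property. Let $\gamma:[0,L]\to M^n$ be a geodesic in a complete manifold with $\mathrm{Ric}\ge-k$ and $\vartheta(\gamma(0),1)\ge\theta$. Then $\vartheta(\gamma(s),r)\ge\theta-\epsilon$ for all $s\le L-\delta$ and $r\le r_0$.*

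### 3.2. Auxiliary theorems

The first statement is standard, and we prove it for completeness in Appendix A.

**Theorem 3.3** (Vertex limits). *For every $x\in X$, $\ \mathcal N(x,t)\to\log\Theta(x)$ as $t\to0$.*

The next three statements complete Theorem 1.4. They are proved in Section 6 and Appendices B and C.

**Theorem 3.4** (Volumes of balls). *Let $X$ be a noncollapsed Ricci limit of dimension $n=N$. For $s_1,s_2\in\Lambda$ and $r\le\delta/4$,*
$$\big|\mathcal H^n(B_r(\gamma(s_1)))-\mathcal H^n(B_r(\gamma(s_2)))\big|\lesssim r^n|s_1-s_2|^{1/2}.$$

**Theorem 3.5** (Failure of the Lipschitz rate). *Let $n\ge3$. There are $c,v>0$ such that, for every $\ell\in(0,1)$, one can find a complete $n$-manifold with $\mathrm{Ric}\ge-1$, a geodesic $\gamma:\mathbb R\to M$ with $\operatorname{Vol}B_1(\gamma(0))\ge v$, and a radius $r\in(0,\ell)$, such that*
$$\frac{\operatorname{Vol}B_r(\gamma(\ell))}{\operatorname{Vol}B_r(\gamma(0))}\ge1+c\sqrt\ell .$$

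**Theorem 3.6** (A collapsed example). *There is a Ricci limit $X$ of $6$-manifolds, and a geodesic $\gamma:\mathbb R\to X$, such that the singular set of $X$ is exactly $\gamma((-1,1))$. At all other points the tangent cone is $\mathbb R^4$. The only geodesic from $\gamma(-1)$ to $\gamma(1)$ is $\gamma|_{[-1,1]}$.*

### 3.3. Proof of the main theorem

Proposition 4.1 gives the Lipschitz property, the bounds $0\le\mathfrak c\le e^{2k}$, and (1.1). Proposition 5.1 gives $\int_\Lambda\mathfrak a\,ds\lesssim t$. Integrating (1.1) gives the first estimate in (3.1). Taking its square root and using Cauchy–Schwarz gives the second.

**The mean value argument.** If $\Theta\circ\gamma\equiv\infty$ on $(0,L)$, there is nothing more to prove. Otherwise, pick an interior point $\gamma(s_0)$ of finite density, and take $\delta$ so small that $s_0\in\Lambda$.

By (2.4), $\mathcal N(s_0,\cdot)$ is bounded on $(0,1]$. By the first estimate in (3.1), $\mathcal N$ is then bounded on $\Lambda\times(0,1]$. Integrating (2.5) from the vertices, we find
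$$\int_0^1\int_\Lambda\mathfrak c(s,t)\,ds\,\frac{dt}t<\infty.$$
Since $dt/t$ has infinite mass near $0$, there are $t_i\to0$ with $\int_\Lambda\mathfrak c(s,t_i)\,ds\to0$.

The second estimate in (3.1) now gives
$$\mathcal N(s,t_i)-\mathcal N(s_0,t_i)\to0\qquad\text{for every }s\in\Lambda.$$
By Theorem 3.3, $\Theta(\gamma(s))=\Theta(\gamma(s_0))$. Letting $\delta\to0$ proves constancy on $(0,L)$. The comparison with the endpoints follows from lower semicontinuity. ∎

**Conclusions.** We prove Corollary 3.2. Item 1 follows at once, since the regular set of a noncollapsed space is $\{\Theta\ge1\}$.

For item 2, a tangent cone at an interior point is a metric cone with a line through its vertex. It splits, and noncollapsed Ricci limits have no codimension-one singular stratum [CC]. It is therefore the product of $\mathbb R$ with the cone over a circle. This circle has length $2\pi\Theta$, which is constant along the geodesic.

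Suppose item 3 fails for manifolds $M_i$, parameters $s_i\le L-\delta$ and radii $r_i\to0$. By monotonicity, $\vartheta(\gamma_i(s_i),r)<\theta-\epsilon$ for all $r\ge r_i$. A subsequence converges to a noncollapsed limit with a geodesic $\gamma$ such that $\Theta(\gamma(0))\ge\theta$ and $\Theta(\gamma(s))\le\theta-\epsilon$ for some $s\le L-\delta$. This contradicts Theorem 3.1. ∎

## 4. The mixed Bochner estimate

The aim of this section is the following proposition.

**Proposition 4.1.** *Fix $t\in(0,1]$. The functions $P_tb\circ\gamma$ and $\mathcal N(\cdot,t)$ are Lipschitz. For almost every $s$, we have $\mathfrak a\ge0$, $\ 0\le\mathfrak c\le e^{2kt}$, and*
$$|\partial_s\mathcal N|^2\le\frac N{2t}\,\mathfrak a\,\mathfrak c .$$

We write $\sigma=e^{2kt}$ and $\kappa=2t/N$, and drop $t$ from the notation for $p$, $\mu$, $E$ and $I$.

### 4.1. A pointwise Bochner inequality

The axis may have measure zero, so we need (2.3) at every point.

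**Lemma 4.2.** *Let $f$ be locally Lipschitz, with $|f|+|\nabla f|\le Ce^{d_o^2/(40t)}$ for some $o\in X$ and $C>0$. Then, at every $x\in X$,*
$$(\operatorname{lip}P_tf)^2(x)+\kappa\Big(\int\langle\nabla f,\nabla p_x\rangle\,dm\Big)^2\le\sigma\int|\nabla f|^2d\mu_x. \tag{4.1}$$

*Proof.* Put
$$F=P_tf,\qquad Q(x)=\int|\nabla f|^2d\mu_x,\qquad J_f(x)=\int\langle\nabla f,\nabla p_x\rangle\,dm.$$

Suppose first that $f$ has compact support. By self-adjointness,
$$-J_f(x)=\int p_{x,t/2}\,\Delta P_{t/2}f\,dm,$$
which is a continuous representative of $\Delta F$. The function $\sigma Q-\kappa J_f^2$ is thus continuous, and by (2.3) it bounds $|\nabla F|^2$ almost everywhere. Let $G$ be its square root. The Sobolev-to-Lipschitz property gives
$$|F(x)-F(y)|\le d(x,y)\sup_{\overline B_{d(x,y)}(x)}G. \tag{4.2}$$

In general, multiply $f$ by $1$-Lipschitz cutoffs which increase to $1$. By (2.1) and the at most exponential growth of volume, the corresponding functions $F,Q,J_f$ converge locally uniformly. Hence $G$ is still well defined and continuous, and (4.2) persists. Letting $y\to x$ gives (4.1). ∎

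The lemma applies to $b$, and shows that $P_tb$ is $\sqrt\sigma$-Lipschitz. In particular $\mathfrak a\ge0$.

It also applies to $\ell_x:=\log p_x$. Indeed, (2.1) with $\epsilon=1/10$ shows that $\ell_x$ grows at most quadratically and that
$$|\nabla\ell_x|\le Ct^{-1/2}e^{d_x^2/(40t)}. \tag{4.3}$$

### 4.2. Proof of Proposition 4.1

**Step 1: A barrier for the entropy.** Relative entropy is nonnegative, so
$$P_t\ell_x(y)\le E(y)\quad\text{for all }y,\qquad P_t\ell_x(x)=E(x). \tag{4.4}$$
Thus $E(x)-E(y)\le P_t\ell_x(x)-P_t\ell_x(y)$. By (4.1), (4.3) and (2.1), the slope of $P_t\ell_x$ on a bounded set is bounded uniformly for $x$ in that set. Hence $E$ is locally Lipschitz.

**Step 2: A nonnegative quadratic form.** Fix $s\in(0,L)$ at which $E\circ\gamma$ and $P_tb\circ\gamma$ are differentiable, with derivatives $E'$ and $a$. Put $x=\gamma(s)$, $\ I=I(x)$ and $J=\int\langle\nabla b,\nabla p_x\rangle\,dm$. For $\alpha\in\mathbb R$ and $\lambda\ge0$, consider
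$$f=\alpha b+\lambda\ell_x.$$

By (4.4), $P_tf\le\alpha P_tb+\lambda E$, with equality at $x$. Moving along $\gamma$ in the direction in which the right side decreases, we obtain
$$\operatorname{lip}P_tf(x)\ge|\alpha a+\lambda E'|.$$
Since $|\nabla b|\le1$, inequality (4.1) gives
$$(\alpha a+\lambda E')^2+\kappa(\alpha J+\lambda I)^2\le\sigma(\alpha^2+2\alpha\lambda J+\lambda^2I).$$
Both sides are even in $(\alpha,\lambda)$, so this holds on all of $\mathbb R^2$. Using $\mathfrak a=\sigma-a^2$ and $\mathfrak c=\sigma-\kappa I$, it reads
$$\begin{pmatrix}\mathfrak a-\kappa J^2&\mathfrak cJ-aE'\\ \mathfrak cJ-aE'&\mathfrak cI-E'^2\end{pmatrix}\ge0. \tag{4.5}$$
In particular $\mathfrak cI\ge0$. Since $\mathfrak c=\sigma$ when $I=0$, we have $0\le\mathfrak c\le\sigma$ in all cases.

**Step 3: The off-diagonal term.** By (4.5) and Cauchy–Schwarz in $\mathbb R^2$,
$$\begin{aligned}|aE'|&\le|\mathfrak cJ-aE'|+\mathfrak c|J|\\&\le\sqrt{\mathfrak a-\kappa J^2}\,\sqrt{\mathfrak cI-E'^2}+\sqrt{\kappa J^2}\,\sqrt{\mathfrak c^2/\kappa}\\&\le\sqrt{\mathfrak a}\,\sqrt{\mathfrak cI+\mathfrak c^2/\kappa-E'^2}.\end{aligned}$$
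Now $\mathfrak cI+\mathfrak c^2/\kappa=\sigma\mathfrak c/\kappa$. Squaring gives
$$(a^2+\mathfrak a)E'^2\le\sigma\,\mathfrak a\mathfrak c/\kappa.$$
As $a^2+\mathfrak a=\sigma$ and $\partial_s\mathcal N=-E'$, the proposition follows. ∎

## 5. Control of the axial defect

This is the step which uses that $\gamma$ is minimising.

**Proposition 5.1.** *For $t\in(0,1]$, we have $\int_\Lambda\mathfrak a(s,t)\,ds\lesssim t$.*

*Proof.* Let $y$ lie within distance $\delta/2$ of $\gamma(\Lambda)$. Then $b(y)$ and $\bar b(y)$ belong to $[\delta/2,L]$. By (2.2) and Cauchy–Schwarz, $P_tb(y)\le e^{kt/2}(b(y)^2+2Nt)^{1/2}$, and similarly for $\bar b$. Hence
$$P_tb(y)\le b(y)+Ct,\qquad P_t\bar b(y)\le\bar b(y)+Ct. \tag{5.1}$$

The triangle inequality gives $b+\bar b\ge L$, with equality on $\gamma$. Therefore
$$P_tb(\gamma(s))=s+O(t)\qquad\text{for }s\in\Lambda.$$
Since $|a|\le e^{kt}$, we have $\mathfrak a\le2e^{kt}(e^{kt}-a)$. It follows that
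$$\int_\Lambda\mathfrak a\,ds\le2e^{kt}\big((e^{kt}-1)|\Lambda|+O(t)\big)\lesssim t.\qquad∎$$

## 6. Control of the volumes of balls

We now prove Theorem 3.4. It is enough to treat smooth manifolds and radii $r\le\delta/2$.

Indeed, Ricci limits are non-branching [De], so $\gamma|_{[\delta/2,L-\delta/2]}$ is the only geodesic between its endpoints. It is therefore a limit of geodesics in the approximating manifolds. We apply the smooth estimate to these, with $\delta/2$ in place of $\delta$, and use volume convergence.

### 6.1. Smoothing of the distance function

**Lemma 6.1.** *For each $\rho\le\delta/2$ there is $t(\rho)\in[\rho^2/4,\rho^2/2]$ such that, with $h_\rho=P_{t(\rho)}b$, the function*
$$q_\rho(s):=\frac1{\operatorname{Vol}B_\rho(\gamma(s))}\int_{B_\rho(\gamma(s))}\big(|\nabla^2h_\rho|+\rho^{-2}|h_\rho-b|\big)$$
*satisfies $\|q_\rho\|_{L^2(\Lambda)}\lesssim1$.*

*Proof.* Let $T=\rho^2$. By (2.1), the mean over $B_\rho(x)$ of a function $f\ge0$ is $\lesssim P_tf(x)$ whenever $t\in[T/4,T]$.

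The function $z=1-e^{-2kt}|\nabla P_tb|^2$ is nonnegative. By Bochner's formula,
$$(\partial_t-\Delta)z\ge2e^{-2kt}|\nabla^2P_tb|^2.$$
A nonnegative supersolution dominates the Duhamel integral of its source, so
$$\int_0^TP_{T-t}|\nabla^2P_tb|^2(\gamma(s))\,dt\lesssim z(\gamma(s),T)\le\mathfrak a(s,T).$$
Integrate over $\Lambda$ and use Proposition 5.1. There is then $t\in[T/4,T/2]$ with
$$\int_\Lambda P_{T-t}|\nabla^2P_tb|^2(\gamma(s))\,ds\lesssim1.$$
This choice of $t(\rho)$ controls the Hessian term.

For the other term, let $\mathsf e=b+\bar b-L\ge0$. By (5.1), we have $|h_\rho-b|\le\mathsf e+CT$ on $B_\rho(\gamma(s))$, and $P_T\mathsf e(\gamma(s))\lesssim T$. The mean of $|h_\rho-b|$ is thus $\lesssim\rho^2$. ∎

### 6.2. Proof of Theorem 3.4

Fix $s\in\Lambda$ and $x=\gamma(s)$. Let $\mathcal J(r,\theta)$ be the volume density in polar coordinates at $x$, set to zero at and beyond the cut locus. Define
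$$\Phi(s,r):=\int_{S^{n-1}}\langle\gamma'(s),\theta\rangle\,\mathcal J(r,\theta)\,d\theta.$$
Differentiate $\int_M\chi(d(\gamma(s),y))\,dy$ in $s$ for test functions $\chi$, using the first variation of distance. This shows that, for almost every $r$,
$$\operatorname{Vol}B_r(\gamma(s_2))-\operatorname{Vol}B_r(\gamma(s_1))=\int_{s_1}^{s_2}\Phi(s,r)\,ds.$$
The left side is continuous in $r$. It therefore suffices to prove that $\|\Phi(\cdot,r)\|_{L^2(\Lambda)}\lesssim r^n$.

Put $\rho_j=2^{-j}r$. Let $\xi(\tau)=\exp_x(\tau\theta)$ be a geodesic whose cut time exceeds $r$, and set
$$f_j=h_{\rho_j}\circ\xi,\qquad D_j(\theta)=\int_{\rho_j/4}^{\rho_j}\big(|f_j''|+\rho_j^{-2}|f_j-b\circ\xi|\big)\,d\tau.$$
We have $|f_j'(\rho_j)-f_j'(\rho_{j+1})|\le D_j$. On an interval of length $l$, any smooth function satisfies $\sup|f'|\lesssim\int|f''|+l^{-2}\int|f|$. Applied to $f_j-f_{j+1}$ on $[\rho_j/4,\rho_j/2]$, this gives
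$$|f_j'(\rho_{j+1})-f_{j+1}'(\rho_{j+1})|\lesssim D_j+D_{j+1}.$$

Since $b$ is smooth near $x$, we have $P_tb\to b$ in $C^1$ near $x$. Thus $f_j'(\rho_j)\to\langle\gamma'(s),\theta\rangle$. Summing from the vertex, we obtain
$$|\langle\gamma'(s),\theta\rangle-f_0'(r)|\lesssim\sum_{j\ge0}D_j(\theta). \tag{6.1}$$

By volume comparison, $\mathcal J(r,\theta)\lesssim(r/\tau)^{n-1}\mathcal J(\tau,\theta)$ for $\tau\le r$, and $\operatorname{Vol}B_{\rho_j}(x)\lesssim\rho_j^n$. Hence
$$\int D_j\,\mathcal J(r,\theta)\,d\theta\lesssim2^{j(n-1)}\rho_j^n\,q_{\rho_j}(s)=2^{-j}r^nq_{\rho_j}(s).$$
The divergence theorem gives
$$\Big|\int f_0'(r)\,\mathcal J(r,\theta)\,d\theta\Big|=\Big|\int_{B_r(x)}\Delta h_r\Big|\lesssim r^nq_r(s).$$
For a fixed smooth function, this identity holds at almost every radius, and then at every radius by right continuity.

Integrating (6.1), we conclude that
$$|\Phi(s,r)|\lesssim r^n\sum_{j\ge0}2^{-j}q_{\rho_j}(s).$$
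Lemma 6.1 gives the required $L^2$ bound. ∎

## Appendix A. Vertex limits

We prove Theorem 3.3. If $\Theta(x)=\infty$, it follows from (2.4). Suppose that $\Theta=\Theta(x)$ is finite, and let $t_i\to0$.

A subsequence of $(X,t_i^{-1/2}d,t_i^{-N/2}m,x)$ converges to an RCD$(0,N)$ space $(Y,d_Y,m_Y,o)$ with
$$m_Y(B_R(o))=\Theta\,\omega_NR^N\qquad\text{for all }R>0. \tag{A.1}$$
The number $\mathcal N(x,t_i)$ is the normalised entropy of the rescaled space at time $1$. The heat kernels converge locally uniformly [AHT], and (2.1) controls the tails of $p\log p$ uniformly. Thus $\mathcal N(x,t_i)\to\mathcal N_Y(o,1)$.

By Laplacian comparison [Gi], the measure $2Nm_Y-\Delta d_o^2$ is nonnegative. Its integral against a compactly supported function $\chi(d_o^2)$ is
$$\int\big(2N\chi(d_o^2)+4d_o^2\chi'(d_o^2)\big)\,dm_Y,$$
which vanishes by (A.1). Hence $\Delta d_o^2=2N$.

It follows that $\Theta^{-1}(4\pi t)^{-N/2}e^{-d_o^2/4t}$ solves the heat equation in $L^2$. It has unit mass and converges to $\delta_o$ as $t\to0$, so it is the heat kernel at $o$. A direct computation gives $\mathcal N_Y(o,1)=\log\Theta$. ∎

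## Appendix B. Failure of the Lipschitz rate

Both examples have the form $ds^2+g_s$. With $S=\frac12g_s^{-1}\partial_sg_s$, the Ricci tensor has components
$$\begin{aligned}\mathrm{Ric}(\partial_s,\partial_s)&=-\partial_s\operatorname{tr}S-|S|^2,\\ \mathrm{Ric}(\partial_s,\cdot)&=\operatorname{div}S-d\operatorname{tr}S,\\ \mathrm{Ric}^{\top}&=\mathrm{Ric}_{g_s}-\partial_sS-(\operatorname{tr}S)S.\end{aligned} \tag{B.1}$$
The $s$-lines are minimising geodesics, because $|\nabla s|=1$. We now prove Theorem 3.5.

### B.1. The metric

On $\mathbb R^2$, use the coordinates $\rho=|y|^2/2$ and the angle $\theta$. Fix a smooth nonzero $\chi\ge0$ supported in $[1,2]$, and put
$$G_\tau=\frac{d\rho^2}{F_\tau}+F_\tau\,d\theta^2,\qquad F_\tau=\rho+\frac\rho{1+\rho}+\tau\chi(\rho).$$
These metrics are smooth. They have area form $d\rho\,d\theta$ and Gauss curvature $K_\tau=-F_\tau''/2$.

Choose $\tau_*,c_0>0$ so that, for $0\le\tau\le\tau_*$, we have $K_\tau>0$ everywhere and $K_\tau\ge c_0$ on $\Omega=\{1\le\rho\le2\}$. Then $\rho\le F_\tau\le2\rho$, so $G_\tau$ is uniformly bi-Lipschitz to the flat metric.

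Fix a smooth nondecreasing function $\tau_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define $\tau$ and $\psi$ by
$$\tau(s)=\eta\sqrt\ell\,\tau_0(s/\ell),\qquad\psi''=-A\tau'^2,\qquad\psi(0)=\psi(\ell)=0.$$
The constant $A$ is chosen below, depending only on the family $G_\tau$. We then take $\eta\le\tau_*$ so small that
$$|\psi'|\le A\eta^2\int\tau_0'^2\le\frac12.$$
Neither constant depends on $\ell$. Let $M$ be the product of $\mathbb R^{n-3}$ with
$$\big(\mathbb R\times\mathbb R^2,\ ds^2+\lambda(s)^2G_{\tau(s)}\big),\qquad\lambda=\epsilon e^{\psi},$$
and let $\gamma$ be the $s$-axis.

The metric is complete. On $\{|s|\le3\}$ it is bi-Lipschitz to a flat slab, uniformly in $\ell$ and $\epsilon$. This gives the lower volume bound.

### B.2. Control of the Ricci curvature

We have $S=\psi'\,\mathrm{Id}+\tau'Z_\tau$, where $Z_\tau=\frac12G_\tau^{-1}\partial_\tau G_\tau$ is trace-free and supported in $\Omega$. Outside $[0,\ell]\times\Omega$, formulas (B.1) and $\psi''\le0$ give $\mathrm{Ric}\ge-2\psi'^2\ge-\frac12$.

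On $[0,\ell]\times\Omega$, for $\epsilon$ small depending on $\ell$, they give
$$\mathrm{Ric}(\partial_s,\partial_s)\ge(2A-C_0)\tau'^2-\tfrac12,\qquad|\mathrm{Ric}(\partial_s,\cdot)|_{g_s}\le\frac{C_0|\tau'|}\lambda,\qquad\mathrm{Ric}^\top\ge\frac{c_0}{2\lambda^2}.$$
Here $C_0$ depends only on the family $G_\tau$. Choose $2A=C_0+2C_0^2/c_0$. The diagonal terms then absorb the mixed term, and $\mathrm{Ric}\ge-\frac12$ everywhere.

### B.3. The volumes

Take $r=4\epsilon$ and let $\epsilon\to0$. At $s=0$ and $s=\ell$, the metric rescaled by $\epsilon^{-2}$ converges smoothly to $\mathbb R^{n-2}\times(\mathbb R^2,G_{\tau(s)})$. Therefore $\epsilon^{-n}\operatorname{Vol}B_r(\gamma(s))\to\mathcal V(\tau(s))$, where
$$\mathcal V(\tau)=2\pi\omega_{n-2}\int_0^\infty\big(16-D_\tau(\rho)^2\big)_+^{(n-2)/2}d\rho,\qquad D_\tau(\rho)=\int_0^\rho F_\tau^{-1/2}.$$

We have $D_\tau\le D_0$ everywhere. On $[2,3]$ we have $2\le D_\tau\le D_0-c\tau$ and $D_0\le2\sqrt3<4$. Hence $\mathcal V(\tau)\ge\mathcal V(0)+c'\tau$.

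Since $\tau(0)=0$ and $\tau(\ell)=\eta\sqrt\ell$, the theorem follows for small $\epsilon$. ∎

## Appendix C. A collapsed limit with nonconvex regular set

We prove Theorem 3.6. The construction places a fixed amount of curvature in each of a sequence of longer and longer ranges of scales. At regular points of the axis, this amount is spread over the range. At singular points, part of it is concentrated at a single scale.

Primes denote $\partial_x$ and dots denote $\partial_s$.

### C.1. The profiles

The function $\varphi(x)=e^{2x}(1+e^{2x})^{-13/12}$ decays exponentially at both ends. Differentiating its logarithm gives
$$-\tfrac16\varphi\le\varphi'\le2\varphi,\qquad-\tfrac{13}{12}\varphi\le\varphi''\le4\varphi. \tag{C.1}$$
For a small $\eta>0$ and $J\in\mathbb N\cup\{\infty\}$, define the measures
$$\nu_0=\eta\sum_{j=1}^J\frac{\mathbf 1_{[-(j+1)^2,-j^2]}}{2j+1}\,dx,\qquad\nu_1=\eta\sum_{j=1}^J\delta_{-j^2}.$$
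Put $u_i=\varphi*\nu_i$ and $U_i(x)=-\int_x^\infty u_i$. The masses which $\nu_0$ and $\nu_1$ give to a half-line $[x,\infty)$ differ by at most $\eta$. Thus, uniformly in $J$,
$$0<u_i\lesssim\eta,\qquad|U_1-U_0|\lesssim\eta.$$

Fix a smooth function $\tau(s)$ with $0<\tau<\pi/2$ on $(-1,1)$ and $\tau=0$ elsewhere. Set
$$u=\cos^2\!\tau\,u_0+\sin^2\!\tau\,u_1,\qquad U=\cos^2\!\tau\,U_0+\sin^2\!\tau\,U_1.$$
Then $U'=u$, and $u$ satisfies (C.1). The first two $s$-derivatives of $u$ and $U$ are bounded uniformly in $J$. Moreover,
$$|\dot u|+|\dot u'|\lesssim|\cos\tau|\,u_0+|\sin\tau|\,u_1\lesssim\sqrt u. \tag{C.2}$$

### C.2. The metrics and their Ricci curvature

On $\mathbb R^3\setminus\{0\}$, let $x=\log|y|$. For finite $J$, consider on $\mathbb R\times\mathbb R^3\times S^2$ the metric
$$g_J=ds^2+e^{2A}dx^2+e^{2B}g_{S^2}+\epsilon_J^2e^{2D}g_{S^2},$$
where
$$A=x-U+u,\qquad B=x-U,\qquad 2D=3U-u.$$
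The functions $u$ and $U$ are bounded and smooth in $(s,|y|^2)$, and $u$ vanishes at $y=0$. So $g_J$ is smooth and complete.

Since $A+2B+2D=3x$ does not depend on $s$, the tensor $S=\operatorname{diag}(\dot A,\dot B,\dot B,\dot D,\dot D)$ is trace-free. Both $S$ and $\partial_sS$ are bounded uniformly in $J$.

The Ricci tensor of a slice $\{s=\mathrm{const}\}$ is diagonal. Its eigenvalues, multiplied by $e^{2A}$, are
$$\begin{aligned}&-2\big(B''+B'(B'-A')\big)-2\big(D''+D'(D'-A')\big)&&=3u+u''+O(u^2),\\&e^{2A-2B}-B''-B'(3-2A')&&=u+3u'+O(u^2),\\&\epsilon_J^{-2}e^{2A-2D}-D''-D'(3-2A')&&=\epsilon_J^{-2}e^{2A-2D}+O(u).\end{aligned}$$
By (C.1), the first two are at least $u/4$ once $\eta$ is small, independently of $J$. For finite $J$ the function $ue^{-2x}$ is bounded. The third is therefore also at least $u/4$ if $\epsilon_J\le1/J$ is small enough.

The only mixed component in (B.1) is the radial one. By (C.2), it equals
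$$e^{-A}\big(\dot A'+2B'(\dot A-\dot B)+2D'(\dot A-\dot D)\big)=e^{-A}\,O(|\dot u|+|\dot u'|+u)=O(e^{-A}\sqrt u).$$
By Young's inequality, the radial eigenvalue, which is at least $\frac14ue^{-2A}$, absorbs it at the cost of a bounded multiple of $ds^2$. Hence $\mathrm{Ric}_{g_J}\ge-C$, with $C$ independent of $J$.

### C.3. The limit and its tangent cones

Let $X$ be the completion of $\mathbb R\times(\mathbb R^3\setminus\{0\})$ for the metric $ds^2+e^{2A}dx^2+e^{2B}g_{S^2}$ with $J=\infty$.

Since $B'\ge\frac12$ and $A-B$ is bounded, the radial distance to the axis is $O(e^B)$, uniformly in $J$. The completion therefore adds exactly the axis $\gamma(s)=(s,0)$.

As $J\to\infty$, the last factor $S^2$ shrinks to a point, because $D\le0$. The rest of the metric converges smoothly away from the axis. If a curve meets a thin tube around the axis, its part between the first entry and the last exit can be replaced by two radial segments and a segment of the axis. This adds at most twice the radius of the tube to its length. Distances thus converge locally uniformly, and $X$ is a Ricci limit.

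Points off the axis are smooth points of dimension $4$. A curve from $\gamma(-1)$ to $\gamma(1)$ which leaves the axis has length greater than $2$, which proves the uniqueness statement.

It remains to compute the tangent cones at $\gamma(s_0)$. Given scales $\lambda_i\to0$, define $x_i\to-\infty$ by $B(x_i,s_0)=\log\lambda_i$. Along a subsequence, $u(x_i+\cdot,s_0)$ converges locally uniformly to a function $\hat u$. The $s$-derivatives of $A$ and $B$ are bounded. By the same tube argument, the tangent cone is then the completion of
$$ds^2+e^{2x-2\int_0^x\hat u}\big(e^{2\hat u}dx^2+g_{S^2}\big). \tag{C.3}$$

If $|s_0|\ge1$, then $u(\cdot,s_0)=u_0$, which tends to $0$ as $x\to-\infty$. So $\hat u=0$, and every tangent cone is $\mathbb R^4$.

If $|s_0|<1$, choose the scales for which $x_i=-i^2$. Then $\hat u=\eta\sin^2\!\tau(s_0)\,\varphi>0$. In (C.3), the planes tangent to the spheres have sectional curvature equal to a positive multiple of
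$$1-e^{-2\hat u}(1-\hat u)^2>0.$$
This tangent cone is not Euclidean, so $\gamma(s_0)$ is singular. ∎
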